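# Marked length spectrum and Möbius rigidity of polyhedral spaces in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a finite, geodesically complete, locally CAT(−1), piecewise hyperbolic complex of any dimension is determined by its marked length spectrum among all compact, geodesically complete, locally CAT(−1) spaces. The same holds for rank one piecewise Euclidean complexes among locally CAT(0) spaces. In the hyperbolic case no group action is needed: every Möbius homeomorphism of boundaries extends to an isometry.

## 1. Introduction

Burns and Katok [BK] conjectured that a closed negatively curved manifold is determined by its marked length spectrum. The same question is asked for compact locally CAT(−1) spaces (see [CL, Wu]). Its group-free form is the *Möbius rigidity problem* (see [Bi2]): does a cross-ratio preserving homeomorphism between the boundaries of two proper, geodesically complete CAT(−1) spaces extend to an isometry? We answer both questions when one of the two spaces is polyhedral.

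### Previous results

For Riemannian manifolds, the conjecture is known for surfaces (Otal [O1], Croke [Cr]), when one metric is locally symmetric (Hamenstädt [H1]), and for nearby metrics (Guillarmou–Lefeuvre [GL]).

For singular spaces, length rigidity is known for:

- graphs (Culler–Morgan [CM], Alperin–Bass [AB]);
- cone surfaces (Hersonsky–Paulin [HP], Bankovic–Leininger [BL], Constantine [Co]);
- simple thick surface amalgams (Wu [Wu]);
- certain metrics on quotients of Fuchsian buildings (Constantine–Lafont [CL]).

In [CL], one metric is piecewise hyperbolic with *nonsingular vertices*, so that every apartment is a hyperbolic plane. It is compared with certain piecewise Riemannian metrics on the same complex. The authors expect rigidity without the vertex condition. In higher dimensions, Beyrer–Fioravanti [BF] treat cube complexes, but with the combinatorial ℓ¹ metric. For general actions with contracting elements, equal length spectra are known to give a rough isometry (Wan–Xu–Yang [WXY]).

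Möbius rigidity is known when one space is a rank one symmetric space (Bourdon [Bo]). Biswas proved it for trees, pinched Riemannian surfaces, and compactly supported deformations [Bi1, Bi2, Bi3]. In general he obtained a (1, log 2)-quasi-isometry [Bi1].

### New results

Let κ ∈ {0, −1}, and let Mⁿ be Euclidean or hyperbolic n-space accordingly. A **κ-polyhedral space** is a proper CAT(κ) space with a locally finite, finite-dimensional triangulation whose closed simplices, in the induced metric, are geodesic simplices of the spaces Mⁿ. The universal cover of any finite, locally CAT(κ) complex with cells of constant curvature κ is such a space. We put no further condition on links, and maximal simplices may have different dimensions.

A space is *geodesically complete* if every geodesic segment extends to a line.

**Theorem A.** *Let X and Y be proper, geodesically complete CAT(−1) spaces, with X (−1)-polyhedral. Every Möbius homeomorphism ∂X → ∂Y is induced by a surjective isometry X → Y.*

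Write ℓ_X(g) = inf_x d(x, gx). A line has *rank one* if it bounds no flat half-plane. An isometry has rank one if it has such an axis.

**Theorem B.** *Let a group Γ, not virtually cyclic, act properly discontinuously, cocompactly and isometrically on proper, geodesically complete CAT(κ) spaces X and Y, with X κ-polyhedral. If κ = 0, assume that some element of Γ has rank one on X. If ℓ_X = ℓ_Y, then there is a Γ-equivariant surjective isometry X → Y.*

The space Y is not assumed to be polyhedral or homeomorphic to X. Theorem B applies in every dimension to:

- closed locally CAT(−1) hyperbolic cone manifolds, such as Gromov–Thurston branched covers;
- compact quotients of hyperbolic buildings, with any piecewise hyperbolic locally CAT(−1) metric, which removes the vertex condition from [CL, Theorem 1.1];
- closed locally CAT(0) piecewise Euclidean manifolds with non-elementary hyperbolic fundamental group;
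- irreducible, geodesically complete, cocompact CAT(0) cube complexes with their Euclidean metric, which have rank one by [CS].

Geodesic completeness cannot be dropped, since attaching a free edge changes no lengths. We do not treat higher rank when κ = 0, and we make no claim about the smooth Burns–Katok conjecture.

### Method

Duchin, Erlandsson, Leininger and Sadanand [DELS] showed that the rigidity of a flat cone surface is carried by its nonsingular geodesics. In their key step (§3.3), a family of non-crossing geodesics sweeps out a region with no interior cone points. That region is developed into the plane, where Euclidean geometry constrains the family.

Our argument has a similar step, for a non-crossing family available in every dimension: the rays along which a convex function grows at unit rate. Almost every point starts such a ray that develops into the model space (§2). This gives a joint convexity inequality for certain separately convex functions on X × Y (§3). The boundary or length data provide such a function, and the inequality produces the isometry (§§4–5).

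We use standard CAT(κ) geometry from [BH], and assume that X is not a point.

## 2. Almost every point starts a ray that unfolds

Let X be κ-polyhedral and geodesically complete. Its simplices are convex, and the interior of a maximal simplex is open in X. We write |uv| for distance in a model space.

Let f: X → ℝ be convex and 1-Lipschitz. Call a segment [x,p], with p ≠ x, **ascending** if f(p) − f(x) = d(x,p). Subsegments and concatenations of ascending segments are ascending geodesic segments. By convexity, so is every geodesic extension of an ascending segment beyond its terminal point.

**Lemma 1.** *If [x,p] and [x′,p′] are ascending, then*

d(x,x′) ≤ |f(x) − f(x′)| + d(p,p′).

*Proof.* Assume f(x) ≤ f(x′) = c. The nearest point projection π onto the closed convex set {f ≤ c} is 1-Lipschitz. Since f is 1-Lipschitz, π(p′) = x′, and π(p) is the point of [x,p] where f = min(c, f(p)). That point is within c − f(x) of x. ∎

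**Straight crossings.** Let σ be a maximal n-simplex and τ a facet of σ. Let σ′ ⊂ Mᵐ be another maximal simplex containing τ, so m ≥ n. A *sheet* S is the intersection of σ′ with the n-plane spanned by τ and an interior point of σ′. If m = n, then S = σ′.

Place σ in that n-plane, on the other side of τ. A *straight crossing* is a model segment from int σ to the relative interior of S, passing through a point q ∈ int τ.

A straight crossing is a geodesic of X. Indeed, take points u, u′ on it, near q and on opposite sides. The X-geodesic from u to u′ leaves int σ at a point q′ ∈ τ, so d(u,u′) = |uq′| + |q′u′| ≥ |uu′|. The crossing is thus a local geodesic, hence a geodesic.

**Unfolding.** Let x be interior to a maximal simplex σ ⊂ Mⁿ. Given a segment [x,p] in X, let p̄ ∈ Mⁿ be the endpoint of the model segment with the same initial vector and length. We say that [x,p] **unfolds** if

d(x′,p) ≤ |x′p̄| for all x′ near x.

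Segments contained in σ unfold.

**Lemma 2.** *Let x₁ be an interior point of [x,p]. Suppose [x,x₁] lies in int σ or is a straight crossing. If [x₁,p] unfolds, so does [x,p].*

*Proof.* Work in the model picture of σ, or of σ ∪ S. The model endpoint p̄ of [x₁,p] lies on the continuation of [x,x₁], so it is also the model endpoint of [x,p]. For x′ near x, the model segment [x′,p̄] stays in σ, or in σ ∪ S, until it reaches a point x₁′ near x₁. Hence

d(x′,p) ≤ |x′x₁′| + |x₁′p̄| = |x′p̄|. ∎

Call an interior point of a maximal simplex **regular for f** if it starts arbitrarily long ascending segments that unfold.

**Proposition 3.** *Suppose every point of X starts an ascending segment. Then almost every point of each maximal simplex is regular for f.*

*Proof.* We use downward induction on the dimension n of the maximal simplex σ.

For each (n−1)-simplex τ contained in a maximal simplex of dimension greater than n, choose one such simplex σ′. By induction, almost every point of σ′ is regular. By Fubini's theorem in polar coordinates about the plane of τ, there is a sheet S_τ ⊂ σ′ whose non-regular points form a set B_τ of n-dimensional measure zero. When n = dim X there are no such τ.

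We discard two null subsets of σ.

1. Discard the points x that start an ascending segment ending at a point p of the (n−2)-skeleton. By Lemma 1, x is a Lipschitz function of (p, f(x)). So this set has Hausdorff dimension at most n−1.
2. Discard the points x that start an ascending segment of rational length ending at a point p of some B_τ. For each fixed length, Lemma 1 makes x a 2-Lipschitz function of p. So this set is null.

Let x ∈ int σ be a remaining point. Take a short ascending segment from x and prolong it as follows. Every geodesic prolongation is ascending, so by (1) it leaves each maximal n-simplex through the interior of a facet τ.

If S_τ is not defined, all maximal simplices containing τ have dimension n. By geodesic completeness there is one besides the current simplex. Cross straight into it and continue.

If S_τ is defined, cross straight into S_τ and stop at a relative interior point x₁ at rational distance from x. By (2), x₁ is regular. Append an arbitrarily long ascending segment from x₁ that unfolds. Repeated use of Lemma 2 shows that the resulting ascending segment from x unfolds.

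If we never stop, the path has infinite length, because it cannot revisit a simplex and bounded sets meet only finitely many simplices. By Lemma 2, every initial segment ending inside a maximal simplex unfolds. In both cases x is regular. ∎

## 3. From separate to joint convexity

Put k = −κ ∈ {0,1}. Keep X as in §2, and let Y be a geodesically complete CAT(0) space. Consider a function E: X × Y → ℝ with the following properties.

- **(E1)** E is convex and 1-Lipschitz in each variable separately.
- **(E2)** For each y, every point of X starts an ascending segment for E(·,y).
- **(E3)** If k = 1, then for each x and each unit speed geodesic y(t), the function g(t) = exp E(x,y(t)) satisfies g″ ≥ g.

Differential inequalities are meant in the sense of distributions.

**Proposition 4.** *Let x(t) and y(t) be geodesics of constant speeds a, b ≥ 0, and put φ(t) = E(x(t),y(t)). Then*

φ″ ≥ k(a+b)(b − a − |φ′|).  (∗)

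*In particular, if κ = 0, then E is convex on X × Y.*

Call φ *semiconvex* if φ + Ct² is convex for some C. Since |φ′| ≤ a+b, inequality (∗) implies φ″ ≥ −2a(a+b). Derivatives of uniformly convergent convex functions converge almost everywhere. Hence (∗) is preserved under limits of the geodesic x(t).

*Proof.* **Step 1: support functions.** Suppose that t ranges over a compact interval and x(t) lies in the interior of a maximal simplex σ. Fix t₀. Let [x(t₀),p] be an ascending segment for E(·,y(t₀)) that unfolds, and let T be its length.

The function β(t) = |x(t)p̄| is smooth near t₀, and at t₀ it satisfies

|β′| ≤ a,  β″ = ct(T)(a² − β′²).

Here ct(T) = 1/T if k = 0, and ct(T) = coth T if k = 1. In both cases ct(T) decreases to k as T → ∞.

The function E(p,y(t)) is touched from below at t₀ by a smooth function α that satisfies, at t₀,

|α′| ≤ b,  α″ = k(b² − α′²).

For k = 0, take a supporting line. For k = 1, the function g = exp E(p,y(t)) satisfies g″ ≥ b²g. It therefore lies above the solution g₀ of g₀″ = b²g₀ with the same value and right derivative at t₀. Take α = log g₀ near t₀.

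Near t₀ we now have

φ(t) ≥ E(p,y(t)) − d(p,x(t)) ≥ α(t) − β(t),

with equality at t₀. Using α′² − β′² ≤ (a+b)|α′ − β′|, we obtain at t₀

(α−β)″ ≥ k(a+b)(b − a − |(α−β)′|) − (ct(T) − k)a².  (3.1)

By (E2), at every t₀ we may use one fixed T smaller than the distance from the path to ∂σ. Thus φ has lower support functions everywhere, with second derivatives bounded below uniformly. It follows that φ is semiconvex. So φ″ is a measure with nonnegative singular part, and φ has a second order Taylor expansion almost everywhere, which gives the density of φ″.

If x(t) is regular for E(·,y(t)) for almost every t, we can let T → ∞ in (3.1) at almost every t₀. This proves (∗) in that case.

**Step 2: geodesics in one simplex.** The set of pairs (x,t), with x ∈ int σ regular for E(·,y(t)), is Borel. Indeed, for positive integers i and j, consider the triples (x,t,p) such that:

- [x,p] is ascending for E(·,y(t)), with length in [j,i];
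- x is at distance at least 1/i from ∂σ;
- the unfolding inequality holds on the open ball of radius 1/i about x.

These triples form a compact set. Project to (x,t), take the union over i, and then intersect over j.

For h ∈ Isom(Mⁿ) near the identity, h·x(t) is again a geodesic in int σ. For each t, Proposition 3 shows that h·x(t) is regular for E(·,y(t)) for Haar-almost every h. By Fubini's theorem, Step 1 applies to h·x(t) for almost every h. Letting h tend to the identity proves (∗) for all geodesics in int σ. A further limit proves it for all geodesics in the closed simplex σ.

**Step 3: gluing.** Let c and c* be unit speed lines in X and Y containing the two given geodesics. Put

G(s,t) = E(c(s),c*(t)) + 2(s² + t²).

The line c is a locally finite union of segments, each contained in a closed maximal simplex. By Step 2 and the inequality 2a(a+b) ≤ 4(a²+b²), the function G is convex on each corresponding closed strip of the (s,t)-plane. We claim that it is convex on the whole plane.

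Consider two adjacent strips, meeting say along s = 0. Let t₀ be a point where G(0,·) has a derivative m. Let λ₋ and λ₊ be the left and right derivatives of G(·,t₀) at 0. By (E1), λ₋ ≤ λ₊.

The directional derivative D of G at (0,t₀) is sublinear on each of the half-planes s ≥ 0 and s ≤ 0, and D(0,θ) = mθ. Thus

D(s,θ) ≤ D(s,0) + mθ  and  D(s,0) ≤ D(s,θ) − mθ.

Therefore D(s,θ) = D(s,0) + mθ ≥ λ₊s + mθ. By convexity on each strip, G has an affine support function at (0,t₀), valid on both strips.

Such t₀ are dense and the slopes are locally bounded, so G has such a support function at every point of s = 0. Hence G is convex along every line, as claimed.

It follows that φ is semiconvex, so φ″ is a measure without negative atoms. By Step 2, (∗) holds off a discrete set. It therefore holds everywhere. ∎

## 4. The hyperbolic case

### Busemann functions

In a proper CAT(−1) space, let b_ξ be the Busemann function that vanishes at a base point and decreases towards ξ. For ξ ≠ η put

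H(ξ,η) = min (b_ξ + b_η).

The minimum is attained along the line joining ξ and η. The function H is continuous, being −2 times the Gromov product. A boundary map is *Möbius* if it preserves the cross ratio

H(ξ,η) + H(ξ′,η′) − H(ξ,η′) − H(ξ′,η)

of distinct quadruples.

Along a unit speed geodesic, g = exp b_ξ satisfies g″ ≥ g. Equivalently, for t₁ < t < t₂,

g(t) ≤ [g(t₁) sinh(t₂−t) + g(t₂) sinh(t−t₁)] / sinh(t₂−t₁).  (4.1)

Indeed, (4.1) holds for cosh d(p,·) by comparison. It is preserved by positive multiples, limits and suprema.

### Proof of Theorem A

Identify the two boundaries with one space Z. If Z has two points, both spaces are lines, so assume it has at least three.

Put D = H_X − H_Y. For distinct ξ, η, ζ, the Möbius condition says that

λ(ξ) = ½[D(ξ,η) + D(ξ,ζ) − D(η,ζ)]

does not depend on η and ζ. The function λ is continuous, and D(ξ,η) = λ(ξ) + λ(η). Add λ(ξ) to the function b_ξ on Y. The two spaces now have the same function H.

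Define

E(x,y) = max_{ξ∈Z} [b_ξ(y) − b_ξ(x)].

This is the distance in Biswas's space of Möbius metrics, and the following symmetry is also from [Bi1]. Given ξ, extend the ray from y to ξ to a line with other endpoint η. Then

b_ξ(y) + b_η(y) = H(ξ,η) ≤ b_ξ(x) + b_η(x).

So b_ξ(y) − b_ξ(x) ≤ b_η(x) − b_η(y). The same argument works with X and Y exchanged. Hence

E(x,y) = max_ξ [b_ξ(x) − b_ξ(y)] = max_ξ |b_ξ(x) − b_ξ(y)|.  (4.2)

The definition gives convexity in y and (E3), while (4.2) gives convexity in x. The Lipschitz bounds are clear. Moving x towards a maximizing ξ in the definition gives (E2). Thus Proposition 4 applies.

Let γ be a unit speed line in X from η to ξ. Let γ* be the line in Y with the same endpoints, parametrized so that b_ξ∘γ* = b_ξ∘γ. Then also b_η∘γ* = b_η∘γ. We first show that

E(γ(s),γ*(t)) ≤ log(2 cosh(t−s)).  (4.3)

For ζ ≠ ξ, η, put A = H(ζ,ξ) − b_ξ(γ(0)) and B = H(ζ,η) − b_η(γ(0)). By the definition of H,

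b_ζ(γ(s)) ≥ max(A+s, B−s).

As t → +∞, the distance from γ*(t) to the line joining ζ and ξ tends to zero. So b_ζ(γ*(t)) − t → A. Similarly, b_ζ(γ*(t)) + t → B as t → −∞. Letting t₁ → −∞ and t₂ → +∞ in (4.1) gives

exp b_ζ(γ*(t)) ≤ e^{A+t} + e^{B−t}.

Together these bound b_ζ(γ*(t)) − b_ζ(γ(s)) by log(2 cosh(t−s)). For ζ = ξ or η the difference is ±(t−s). This proves (4.3).

Now fix 0 < δ < 1 and put

φ(t) = E(γ((1−δ)t), γ*(t)),  ψ(t) = 2δ log(2 cosh(t/2)).

Proposition 4 and a direct computation give

φ″ ≥ (2−δ)(δ − |φ′|),  0 < ψ″ < δ − |ψ′|.  (4.4)

By (4.3), φ(t) ≤ δ|t| + o(1) as |t| → ∞, whereas ψ(t) ≥ δ|t|.

If φ − ψ were positive somewhere, it would therefore attain a maximum at some t₀. Since φ is semiconvex, it would be differentiable at t₀, with φ′(t₀) = ψ′(t₀). Its one-sided derivatives would tend to this value as t → t₀. By (4.4), φ − ψ would then be strictly convex near t₀, which is impossible at a maximum.

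Thus φ(0) ≤ ψ(0) = 2δ log 2. Letting δ → 0, we conclude that

E(γ(0),γ*(0)) = 0.

Every x ∈ X is γ(0) for some line γ. By (4.2), there is a point Φ(x) ∈ Y with b_ζ(Φ(x)) = b_ζ(x) for all ζ. In both spaces, geodesic completeness gives

d(p,q) = max_ζ |b_ζ(p) − b_ζ(q)|.

So Φ(x) is unique, and Φ preserves distances. It maps each line γ to γ*. It is therefore surjective and induces the given boundary map. ∎

When |Z| ≥ 3 the extension is unique. An isometry J fixing Z pointwise satisfies b_ξ∘J = b_ξ + c(ξ) for constants c(ξ). Taking minima gives c(ξ) + c(η) = 0 for all ξ ≠ η. Hence c = 0 and J is the identity.

### Proof of Theorem B for κ = −1

The orbit maps give an equivariant homeomorphism ∂X → ∂Y. By a theorem of Otal [O2], this map is Möbius when ℓ_X = ℓ_Y; see [CL, §3] for the CAT(−1) setting. The reason is that the cross ratios of fixed points are limits of ℓ(gⁿhⁿ) − ℓ(gⁿ) − ℓ(hⁿ), and pairs of fixed points are dense.

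Theorem A extends the map to an isometry. By uniqueness, this isometry is equivariant. ∎

## 5. The Euclidean case

Assume the hypotheses of Theorem B with κ = 0, and write ℓ = ℓ_X = ℓ_Y.

An axis has rank one if and only if it is contracting [BeF], if and only if it is Morse [ChS]. The Morse property is invariant under quasi-isometries, so Γ also has a rank one element on Y. We use the following known facts, where W is X or Y.

- **(R1)** If c is a rank one line, all lines whose endpoints are sufficiently close to those of c meet a fixed ball about c(0) [Ba, Lemma III.3.1].
- **(R2)** A line sharing an endpoint with a rank one axis has rank one [Ba, Lemma III.3.3].
- **(R3)** The endpoint pairs of rank one axes of Γ are dense among pairs of distinct points of ∂W [BB; H2, Theorem 1.1].
- **(R4)** For x ∈ X and y ∈ Y, the difference d(y,gy) − d(x,gx) is bounded over g ∈ Γ. This is the main theorem of [WXY], for two non-elementary actions with contracting elements and equal length spectra.

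**Lemma 5.** *For p, q ∈ W and ε > 0, there is h ∈ Γ with ℓ(h) > 1/ε and*

d(p,q) + d(q,hp) < ℓ(h) + ε.

*Proof.* It suffices to treat a dense set of q. By geodesic completeness and (R3), we may assume that q lies on a ray from p to an endpoint of a rank one axis. Extend this ray to a line c, with c(0) = p and c(L) = q. By (R2), c has rank one.

By (R3), choose axes c_n whose endpoints converge to those of c. By (R1), after reparametrizing and passing to a subsequence, they converge to a line c′ parallel to c. By the flat strip theorem, we can arrange that

d(c(s),c′(t))² = (s−t)² + w²

for some w ≥ 0.

Taking powers, choose h_n ∈ Γ translating c_n forwards, with ℓ(h_n) → ∞. Fix T. Travelling from q to c_n(T), then to h_n c_n(−T), and then to h_n p gives, for large n,

d(q,h_n p) ≤ d(q,c_n(T)) + ℓ(h_n) − 2T + d(c_n(−T),p).

Hence

limsup [d(p,q) + d(q,h_n p) − ℓ(h_n)] ≤ L + √((T−L)² + w²) + √(T² + w²) − 2T.

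The right side tends to zero as T → ∞. ∎

Let Γ act diagonally on the CAT(0) product X × Y. For z = (x,y) and z′ = (x′,y′), put

Δ(z,z′) = d(y,y′) − d(x,x′),  E_{z′}(z) = sup_{g∈Γ} |Δ(z,gz′)|.

The function E_{z′} is finite by (R4). It is Γ-invariant and 1-Lipschitz in each of x and y.

**Lemma 6.** *Each function E_{z′} is convex on X × Y.*

*Proof.* Fix g, and apply Lemma 5 in Y with p = gy′ and q = y. We get

d(y,gy′) + d(y,hgy′) < ℓ(h) + ε ≤ d(x,gx′) + d(x,hgx′) + ε.

That is, Δ(z,gz′) < −Δ(z,hgz′) + ε. As ε → 0, the element hg leaves every finite subset of Γ. Lemma 5 in X gives the same statement with the signs reversed. Abbreviating Δ(z,gz′) to Δ, we obtain

sup_g Δ ≤ limsup_{g→∞} (−Δ) ≤ sup_g (−Δ) ≤ limsup_{g→∞} Δ ≤ sup_g Δ.

All these quantities therefore equal E_{z′}(z). The expression sup Δ is convex in y, and sup(−Δ) is convex in x. This proves (E1).

Choose g_n → ∞ with Δ(z,g_n z′) → E_{z′}(z). Let p_n be the point of [x,g_n x′] at distance 1 from x. Then E_{z′}(p_n,y) ≥ Δ(z,g_n z′) + 1. For any limit point p of the p_n, the segment [x,p] is thus ascending. This proves (E2), and Proposition 4 applies. ∎

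### Proof of Theorem B for κ = 0

Fix z₀ ∈ X × Y. The set {E_{z₀} ≤ E_{z₀}(z₀)} is nonempty, closed, convex and Γ-invariant. Since Γ acts cocompactly on X, the definition of E_{z₀} shows that this set lies within bounded distance of Γz₀.

All its nonempty invariant subsets therefore meet one compact set. By Zorn's lemma, it contains a minimal nonempty closed convex invariant subset R. By (R4), Δ is bounded on R × R.

For z ∈ R put

ρ(z) = sup_{z′∈R} |Δ(z,z′)| = sup_{z′∈R} E_{z′}(z).

This function is continuous and invariant, and it is convex by Lemma 6. By minimality, each of its nonempty sublevel sets is R. So ρ is a constant m. We show that m = 0.

**Claim.** *For z′ = (x′,y′) ∈ R and x ∈ X, there is y″ ∈ Y with (x,y″) ∈ R and d(y′,y″) = d(x′,x).*

Extend [x′,x] to a ray c. Choose z_n = (x_n,y_n) ∈ Γz′ with d(x_n,c(n)) bounded. Since Δ is bounded, d(y′,y_n)/d(x′,x_n) → 1.

Take the point of [z′,z_n] ⊂ R at the fraction d(x′,x)/d(x′,x_n) of its length. Its first coordinate tends to x, and the distance from its second coordinate to y′ tends to d(x′,x). A subsequential limit proves the claim.

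The claim also holds with X and Y exchanged. Thus R projects onto both factors.

Fix x, and let K = {y : (x,y) ∈ R}. This is a nonempty compact convex set. For z = (x,y) ∈ R and z′ ∈ R, the claim gives y″ ∈ K with

|Δ(z,z′)| = |d(y,y′) − d(y″,y′)| ≤ d(y,y″).

Conversely, Δ(z,(x,y″)) = d(y,y″) for every y″ ∈ K. Therefore

max_{y″∈K} d(y,y″) = m for every y ∈ K.

Choose two points of K at distance m, and let y be their midpoint. The CAT(0) inequality gives d(y,y″)² ≤ m² − m²/4 for all y″ ∈ K. Hence m = 0.

Thus d(x,x′) = d(y,y′) for all (x,y) and (x′,y′) in R. Since R is invariant and projects onto both factors, it is the graph of an equivariant surjective isometry. ∎

## References

- [AB] R. Alperin, H. Bass, *Length functions of group actions on Λ-trees*, Ann. of Math. Stud. 111 (1987).
- [Ba] W. Ballmann, *Lectures on spaces of nonpositive curvature*, Birkhäuser, 1995.
- [BB] W. Ballmann, M. Brin, *Orbihedra of nonpositive curvature*, Publ. Math. IHÉS 82 (1995).
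- [BL] A. Bankovic, C. Leininger, *Marked-length-spectral rigidity for flat metrics*, Trans. AMS 370 (2018).
- [BeF] M. Bestvina, K. Fujiwara, *A characterization of higher rank symmetric spaces via bounded cohomology*, GAFA 19 (2009).
- [BF] J. Beyrer, E. Fioravanti, *Cross ratios on CAT(0) cube complexes and marked length-spectrum rigidity*, arXiv:1903.02447.
- [Bi1] K. Biswas, *On Moebius and conformal maps between boundaries of CAT(−1) spaces*, arXiv:1203.6212.
- [Bi2] K. Biswas, *Moebius rigidity for simply connected, negatively curved surfaces*, arXiv:1812.11724.
- [Bi3] K. Biswas, *Moebius rigidity for compact deformations of negatively curved manifolds*, arXiv:1812.04888.
- [Bo] M. Bourdon, *Sur le birapport au bord des CAT(−1)-espaces*, Publ. Math. IHÉS 83 (1996).
- [BH] M. Bridson, A. Haefliger, *Metric spaces of non-positive curvature*, Springer, 1999.
- [BK] K. Burns, A. Katok, *Manifolds with non-positive curvature*, Ergodic Theory Dynam. Systems 5 (1985).
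- [CS] P.-E. Caprace, M. Sageev, *Rank rigidity for CAT(0) cube complexes*, GAFA 21 (2011).
- [ChS] R. Charney, H. Sultan, *Contracting boundaries of CAT(0) spaces*, J. Topol. 8 (2015).
- [Co] D. Constantine, *Marked length spectrum rigidity in nonpositive curvature with singularities*, arXiv:1507.04970.
- [CL] D. Constantine, J.-F. Lafont, *Marked length rigidity for Fuchsian buildings*, arXiv:1503.01321.
- [Cr] C. Croke, *Rigidity for surfaces of nonpositive curvature*, Comment. Math. Helv. 65 (1990).
- [CM] M. Culler, J. Morgan, *Group actions on ℝ-trees*, Proc. London Math. Soc. 55 (1987).
- [DELS] M. Duchin, V. Erlandsson, C. Leininger, C. Sadanand, *You can hear the shape of a billiard table: symbolic dynamics and rigidity for flat surfaces*, arXiv:1804.05690.
- [GL] C. Guillarmou, T. Lefeuvre, *The marked length spectrum of Anosov manifolds*, Ann. of Math. 190 (2019).
- [H1] U. Hamenstädt, *Cocycles, symplectic structures and intersection*, GAFA 9 (1999).
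- [H2] U. Hamenstädt, *Rank-one isometries of proper CAT(0)-spaces*, arXiv:0810.3794.
- [HP] S. Hersonsky, F. Paulin, *On the rigidity of discrete isometry groups of negatively curved spaces*, Comment. Math. Helv. 72 (1997).
- [O1] J.-P. Otal, *Le spectre marqué des longueurs des surfaces à courbure négative*, Ann. of Math. 131 (1990).
- [O2] J.-P. Otal, *Sur la géométrie symplectique de l'espace des géodésiques d'une variété à courbure négative*, Rev. Mat. Iberoamericana 8 (1992).
- [WXY] R. Wan, X. Xu, W. Yang, *Marked length spectrum rigidity in groups with contracting elements*, arXiv:2402.10165.
- [Wu] Y. Wu, *Marked length spectrum rigidity for surface amalgams*, arXiv:2310.09968.
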